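# A state that is Bell local for all projective measurements but nonlocal for POVMs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a full-rank state on $\mathbb C^{14}\otimes\mathbb C^3$ that has a local hidden variable model for all projective measurements, yet violates the CGLMP inequality with three-outcome POVMs. The two standard definitions of a Bell-local state are therefore inequivalent. The same state proves a conjecture of Nguyen and Gühne on two-outcome measurements. The main tool is a rigidity theorem for a configuration of nine vectors.

## 1. The problem and the result

All measurements have finitely many outcomes. A state $\rho$ is *local* for given classes of measurements if there are a probability measure $\mu$ and response probabilities such that
$$\operatorname{tr}[\rho(P_a\otimes M_b)]=\int p(a|P,\lambda)\,q(b|M,\lambda)\,d\mu(\lambda)$$
for all measurements $P$ of Alice and $M$ of Bob in those classes.

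Werner [2] found entangled states that are local for all projective measurements (PVMs). Barrett [3] did the same for all POVMs. This left a basic question, stated for example in [4]:

> Is every state that is local for all PVMs also local for all POVMs?

**Previous results.**

- Vértesi and Bene [5] showed that POVMs can increase a Bell violation. Zhu, Chen, Wang and Zheng [6] recently proved such an advantage analytically against all projective two-qubit strategies. In both works the state is already nonlocal for PVMs.
- Kotowski and Oszmaniec [7] showed that every POVM, depolarized to visibility $0.02$, can be simulated by PVMs. This limits the size of any gap.
- For the weaker notion of steering, PVMs and POVMs are equivalent on two-qubit Werner states [8], on two-qubit states with maximally mixed marginals [9], and on Werner states in every dimension [10].
- Nguyen and Gühne [11] separated two-outcome from three-outcome measurements for steering. They conjectured that some state is Bell local for all two-outcome measurements and nonlocal with more outcomes.
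- Hidden nonlocality [12] uses sequences of measurements, so it does not decide the question.

We answer the question in the negative and prove the conjecture of [11]. To my knowledge both were open.

**The state.** The indices $i,j,k$ run over $\mathbb Z_3$, and $\omega=e^{2\pi\mathrm i/3}$. Bob's space $\mathbb C^3$ has basis $|0\rangle,|1\rangle,|2\rangle$. Put $D=\operatorname{diag}(-1,1,1)$ and
$$e_i=\tfrac1{\sqrt3}\sum_n\omega^{in}|n\rangle,\qquad f_j=De_j=e_j-\tfrac23(e_0+e_1+e_2),$$
$$u_k=\tfrac1{\sqrt2}(e_{k+1}-e_{k-1})=\tfrac1{\sqrt2}(f_{k+1}-f_{k-1}).$$
Let $\Gamma$ be the set of these nine unit vectors. Let $E=(e_ie_i^*)$ and $F=(f_jf_j^*)$ be the two basis measurements.

Alice's space is $K\oplus A_2\oplus A_3$, of dimension $9+2+3$. The summands have orthonormal bases $(\eta_g)_{g\in\Gamma}$, $(|n\rangle_2)_{n=1,2}$ and $(|n\rangle_3)_{n=0,1,2}$. Let $\Phi_2$ and $\Phi_3$ be the projections onto $2^{-1/2}\sum_{n=1}^2|n\rangle_2|n\rangle$ and $3^{-1/2}\sum_{n=0}^2|n\rangle_3|n\rangle$. Define
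$$\kappa=\frac19\sum_{g\in\Gamma}\eta_g\eta_g^*\otimes gg^*,\qquad \tau_t=\frac t2(\Phi_2+\Phi_3)+(1-t)\frac{I}{42},$$
$$\rho_\varepsilon=(1-\varepsilon)\kappa+\varepsilon\,\tau_{5/6}.$$

**Theorem.**

1. For every $\varepsilon\in(0,1]$, the state $\rho_\varepsilon$ violates the three-outcome CGLMP inequality. Alice uses two POVMs, and Bob uses $E$ and $F$.
2. There is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, the state $\rho_\varepsilon$ is local for all PVMs of Alice and all POVMs of Bob. The hidden variable takes finitely many values.

**Corollary.** A nonempty open set of states on $\mathbb C^{14}\otimes\mathbb C^3$ consists of states that are local for all PVMs and all two-outcome POVMs, but nonlocal for three-outcome POVMs.

*Proof.* Every two-outcome POVM is a mixture of PVMs. The PVM-local states form a convex set, which contains a neighbourhood of $I/42$ because the separable states do [17]. So $(1-\delta)\rho_{\varepsilon_0}+\delta I/42$ is an interior point. For small $\delta>0$ it still violates the inequality strictly. ∎

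**Method.** Dunkl, Gawron, Holbrook, Puchała and Życzkowski [1] proposed studying the measure that a distribution of unit vectors induces on a numerical range. They call it the *numerical shadow*. A similar measure, which we also call a shadow, appears here on the joint numerical range of Bob's effects, with the uniform distribution on $\Gamma$ in place of Haar measure.

Alice's best Bell score on $\kappa$ is the integral of a convex function against this shadow. It reaches the local bound only if Jensen's inequality is an equality at all nine atoms. Section 4 shows that this leaves essentially one nonlinear function, the one behind CGLMP. Near $\kappa$, locality for all measurements then reduces to a single inequality, which POVMs violate and PVMs do not.

We also borrow the modular form of CGLMP [13, 14], flagged mixtures [12], and outer approximation of measurement sets by polytopes [16].

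## 2. The CGLMP function

Call a function on a product set *additive* if it is a sum of functions of single coordinates. Let $\chi(n)\in\{-1,0,1\}$ be the residue of $n$ modulo 3. Define
$$C(i,j)=\chi(j-i),\qquad L_k^+(i,j)=\chi(k-1-i)+\chi(j-k-1)-1,\qquad L_k^-(i,j)=L_k^+(j,i).$$
The functions $L_k^\pm$ are additive. With rows $i$ and columns $j$,
$$C=\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix},\qquad L_0^+=\begin{pmatrix}-3&-2&-1\\-1&0&1\\-2&-1&0\end{pmatrix}.$$
By cyclic symmetry,
$$C-L_k^+=3\cdot\mathbf 1_{\{(k,k),\,(k,k+1),\,(k-1,k)\}}.\tag{1}$$
Since $C$ is antisymmetric, $L_k^\pm\le\pm C$, and so $L_k^++L_l^-\le0$ for all $k,l$.

Let Alice's two settings have outcomes $a_+,a_-$, and let Bob's have outcomes $i,j$. Every local model then satisfies
$$S:=\langle\chi(a_+-1-i)\rangle+\langle\chi(j-a_+-1)\rangle+\langle\chi(a_--1-j)\rangle+\langle\chi(i-a_--1)\rangle-2\le0.\tag{2}$$
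This is the CGLMP inequality.

For $g\in\Gamma$, let $R_g$ be the set of pairs $(i,j)$ with $\langle e_i,g\rangle\ne0$ and $\langle f_j,g\rangle\ne0$. Thus
$$R_{e_i}=\{i\}\times\mathbb Z_3,\qquad R_{f_j}=\mathbb Z_3\times\{j\},\qquad R_{u_k}=(\mathbb Z_3\setminus\{k\})^2.$$
By (1), for each sign there is exactly one label $k=k^\pm(g)$ such that $L_k^\pm=\pm C$ on $R_g$:
$$k^\pm(e_i)=i\mp1,\qquad k^\pm(f_j)=j\pm1,\qquad k^\pm(u_k)=k.$$

**Lemma 1.** If $Z$ is additive on $\mathbb Z_3^2$ and $Z\le\pm C$, then $Z\le\sum_k\lambda_kL_k^\pm$ for some probability vector $\lambda$.

*Proof.* By transposition it suffices to treat the plus sign. Put $\Delta=C-Z\ge0$, $d_k=\Delta(k,k)$ and $n_k=\Delta(k+1,k)$. Additivity of $Z$ gives
$$\sum d_k=3+\sum n_k,\qquad \Delta(k,k+1)=d_k+d_{k+1}-n_k.$$
Hence
$$m_k:=3-\Delta(k+1,k+2)=d_k-n_k-n_{k-1}.$$
Each $m_k$ is at most $\min(3,d_k)$. A sum of two or three of them is at most $\sum d_k-\sum n_k=3$. Therefore $\sum\max(m_k,0)\le3\le\sum d_k$, and we can choose $t_k\in[\max(m_k,0),d_k]$ with $\sum t_k=3$.

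By (1), the function $C-\sum(t_k/3)L_k^+$ equals $t_k$ at $(k,k)$, equals $3-t_k$ at $(k+1,k+2)$, and vanishes elsewhere. It is therefore at most $\Delta$. Take $\lambda_k=t_k/3$. ∎

## 3. Quantum values

For $Z(i,j)=z(i)+z'(j)$, put $\hat Z=\sum z(i)E_i+\sum z'(j)F_j$.

The operator $X=\sum_i\omega^{-i}E_i$ is the cyclic shift $|n\rangle\mapsto|n+1\rangle$. Also $\chi(n)=(\omega^n-\omega^{-n})/(\mathrm i\sqrt3)$. Hence
$$I+\hat L_k^+=\frac{\omega^{k-1}X-\omega^{k+1}DXD}{\mathrm i\sqrt3}+\text{h.c.}=U_kTU_k^*,$$
where
$$U_k=\operatorname{diag}(1,\mathrm i\omega^k,-\mathrm i\omega^{2k}),\qquad T=\frac1{\sqrt3}\begin{pmatrix}0&1&1\\1&0&\sqrt3\\1&\sqrt3&0\end{pmatrix}.$$
Since $\hat L_k^-=D\hat L_k^+D$, the same formula holds for the minus sign with $DU_k$ in place of $U_k$.

For a three-outcome POVM $P$ on Alice's space, put
$$W^\pm(P)=\sum_k\operatorname{tr}\big[\tau_1\big(P_k\otimes(I+\hat L_k^\pm)\big)\big].$$
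This depends only on the compression of $P$ to $A_2\oplus A_3$. Since $\operatorname{tr}T=0$,
$$\sum_k\operatorname{tr}[\tau_t(P_k\otimes\hat L_k^\pm)]=t\,W^\pm(P)-1.\tag{3}$$
Let $W_0=\frac56+\frac2{3\sqrt3}$. From $1.21<W_0<1.22$ we get
$$\tfrac56W_0>1>\tfrac67\left(W_0-\tfrac1{16}\right).\tag{4}$$

**Lemma 2.** For each sign, some POVM on $A_2\oplus A_3$ has $W^\pm=W_0$. Every PVM on $A_2\oplus A_3$ has $W^\pm\le W_0-\frac1{16}$.

*Proof.* We treat the plus sign. For the minus sign, replace $U_k$ by $DU_k$. Identify $A_3$ with $\mathbb C^3$ and $A_2$ with a separate copy of $\operatorname{span}(|1\rangle,|2\rangle)$. Let $I_2,I_3$ be the projections onto $A_2,A_3$. Put
$$v_k=U_k(0,1,-1)^{\mathsf T}/\sqrt2\in A_2,\qquad \xi_k=U_k(1,1,1)^{\mathsf T}/\sqrt3\in A_3.$$
The $\xi_k$ form an orthonormal basis of $A_3$. The $v_k$ have pairwise inner products $-\frac12$, and $\sum v_kv_k^*=\frac32I_2$.

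The compression of $U_kTU_k^*$ to the last two coordinates is $I_2-2v_kv_k^*$. Let $Y$ be the diagonal matrix of row sums of $T$. Then $Y-T$ is the Laplacian of a triangle with edge weights at least $1/\sqrt3$. So $J_k:=U_k(Y-T)U_k^*$, viewed on $A_3$, satisfies
$$J_k\xi_k=0,\qquad J_k\ge\sqrt3\,(I_3-\xi_k\xi_k^*).$$

Put $Q_k=P_k^{\mathsf T}$. Transposition preserves both POVMs and PVMs. Since $\frac12+\frac16\operatorname{tr}Y=W_0$,
$$W^+(P)=\sum_k\operatorname{tr}Q_k\left[\tfrac14(I_2-2v_kv_k^*)\oplus\tfrac16(Y-J_k)\right]=W_0-\tfrac12\sum_k\langle v_k,Q_kv_k\rangle-\tfrac16\sum_k\operatorname{tr}Q_kJ_k.$$
The POVM $Q_k=\frac23(I_2-v_kv_k^*)\oplus\xi_k\xi_k^*$ attains $W_0$.

Now let $Q$ be a PVM, and put
$$\delta_2=\sum_k\|Q_kv_k\|^2,\qquad \delta_3=\sum_k\left(1-\|Q_k\xi_k\|^2\right)=\sum_k\operatorname{tr}Q_k(I_3-\xi_k\xi_k^*).$$
Then
$$W_0-W^+(P)\ge\tfrac12\delta_2+\tfrac{\sqrt3}6\delta_3\ge\tfrac14(2\delta_2+\delta_3).$$
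The space has dimension five, so some $Q_k$ has rank at most one. For this $k$ we have $\operatorname{tr}Q_kI_2\le1-\|Q_k\xi_k\|^2\le\delta_3$. If $l,m$ are the other two labels, then
$$\tfrac12=|\langle v_l,v_m\rangle|\le\|Q_kv_l\|\,\|Q_kv_m\|+\|Q_lv_l\|+\|Q_mv_m\|\le\delta_3+\sqrt{2\delta_2}\le\delta_3+2\delta_2+\tfrac14.$$
So $2\delta_2+\delta_3\ge\frac14$. ∎

**Proof of part 1 of the Theorem.** In setting $\pm$, Alice outputs $k^\pm(g)$ on $\eta_g$ and uses the optimal POVM of Lemma 2 on $A_2\oplus A_3$. The additive function $L^+_{k^+(g)}+L^-_{k^-(g)}$ vanishes on $R_g$, so $\kappa$ contributes zero to (2). By (3) and (4),
$$S=2\varepsilon\left(\tfrac56W_0-1\right)>0.\qquad∎$$

## 4. Rigidity of the nine-point shadow

### 4.1 The configuration

For $0\ne w\in\mathbb C^3$, let $N(w)=\{g\in\Gamma:g\perp w\}$ and $V(w)=\Gamma\setminus N(w)$. Make $\Gamma$ a graph by joining non-orthogonal vectors.

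Call $w$ an *$e$-direction* if it is parallel to some $e_i$, and define *$f$-directions* likewise. Call a pair of non-parallel vectors *exceptional* if both are $e$-directions or both are $f$-directions. The configuration is invariant under cyclic shifts of the indices and under $D$, which exchanges the $e$'s and the $f$'s.

**Lemma 3.** Let $w,w',w''$ be nonzero.

(a) If $w,w'$ is not an exceptional pair, then $V(w)\cap V(w')$ is nonempty and connected.

(b) If $w''$ is neither an $e$-direction nor an $f$-direction, then $V(w)\cap V(w')\cap V(w'')\ne\emptyset$.

*Proof.* We first claim that $|N(w)|\le2$, except in the following cases, up to scaling:
$$N(e_k)=\{e_{k-1},e_{k+1},u_k\},\quad N(f_k)=\{f_{k-1},f_{k+1},u_k\},\quad N(|0\rangle)=\{u_0,u_1,u_2\}.\tag{5}$$
A vector orthogonal to two $e$'s, two $f$'s or two $u$'s is on this list. Suppose instead that $w\perp e_i,f_j,u_k$. If $i\ne k$, then $w$ is orthogonal to two $e$'s. If $j\ne k$, it is orthogonal to two $f$'s. If $i=j=k$, the three vectors span $\mathbb C^3$, which is impossible. This proves the claim.

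(a) The set has at least three elements. If it is disconnected, it splits into two mutually orthogonal nonempty parts. One part spans a line, so it is a single vector $g$. Then $N(w)\cup N(w')$ contains every neighbour of $g$.

Suppose $g=u_k$. Its neighbours are the six vectors other than $e_k,f_k,u_k$. So $N(w)$ and $N(w')$ are triples avoiding $e_k,f_k,u_k$. There is no such triple in (5).

Suppose $g=e_k$. Its neighbours are $f_0,f_1,f_2,u_{k-1},u_{k+1}$. One of the two vectors, say $w$, is orthogonal to two $f$'s, so $w\parallel f_j$ for some $j$. Then $w'$ is orthogonal to $f_j$ and to some $u_l$ with $l\ne j$. Hence $w'\parallel f_l$, and the pair is exceptional. The case $g=f_k$ is symmetric.

(b) Otherwise $N(w),N(w'),N(w'')$ are three triples from (5) that partition $\Gamma$. Each must contain two of the six vectors $e_i,f_j$. Then $w''$ is an $e$-direction or an $f$-direction. ∎

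### 4.2 Gluing

Call a POVM *ordinary* if its effects are $w_bw_b^*$, with the $w_b$ nonzero and pairwise non-parallel, and if at most two of the $w_b$ are $e$-directions and at most two are $f$-directions.

Every POVM on $\mathbb C^3$ is a classical post-processing of a mixture of $E$, $F$ and an ordinary POVM. To see this, split the effects into rank-one terms and merge parallel terms. Then subtract the largest possible multiples of $E$ and of $F$. The remainder is zero or a multiple of an ordinary POVM.

For a POVM $M$, put $O_g=\{b:M_bg\ne0\}$. Since $\langle g,g'\rangle=\sum_b\langle g,M_bg'\rangle$,
$$\langle g,g'\rangle\ne0\ \Longrightarrow\ O_g\cap O_{g'}\ne\emptyset.\tag{6}$$

**Lemma 4.** Let $M$ be ordinary. Suppose functions $\varphi_g:O_g\to\mathbb R$ are given such that $\varphi_g-\varphi_{g'}$ is constant on $O_g\cap O_{g'}$ whenever $g,g'$ are adjacent. Then there is a function $\ell$ on the outcomes such that each $\varphi_g-\ell$ is constant on $O_g$.

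*Proof.* The vector $e_i=\sum_bw_bw_b^*e_i$ is not in the span of two $f$'s. Therefore:

$(*)$ Each $O_{e_i}$ contains an outcome whose vector is not an $f$-direction.

Apply $(*)$ to an $e_i$ that is parallel to no $w_b$. This gives an outcome $o$ such that $w_o$ is neither an $e$-direction nor an $f$-direction.

For outcomes $b,c$, define $\delta_{bc}(g)=\varphi_g(b)-\varphi_g(c)$ on $V(w_b)\cap V(w_c)$. By hypothesis, $\delta_{bc}$ takes equal values at adjacent vertices. By Lemma 3(a), it is constant unless $w_b,w_c$ is exceptional. Let $\ell(b)$ be the constant value of $\delta_{bo}$. It suffices to prove that
$$\delta_{bc}\equiv\ell(b)-\ell(c)\quad\text{for all }b,c.\tag{7}$$

For a non-exceptional pair, evaluate $\delta_{bc}=\delta_{bo}-\delta_{co}$ at a common point supplied by Lemma 3(b).

For an exceptional pair, we may assume by symmetry that $w_b\parallel f_1$ and $w_c\parallel f_2$. The domain of $\delta_{bc}$ is then $\{e_0,e_1,e_2,u_0\}$. Given $i$, choose $d\in O_{e_i}$ by $(*)$. The pairs $(b,d)$ and $(c,d)$ are not exceptional, so
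$$\delta_{bc}(e_i)=\delta_{bd}(e_i)-\delta_{cd}(e_i)=\ell(b)-\ell(c).$$
Finally, $u_0$ is adjacent to $e_1$, so (7) also holds at $u_0$. ∎

### 4.3 The faces carrying the shadow

Fix a finite list $(M^y)$ of POVMs for Bob. Let $\Omega$ be the product of their outcome sets. For an additive function $Z(h)=\sum_yz_y(h_y)$ on $\Omega$, put $\hat Z=\sum_{y,b}z_y(b)M_b^y$. This does not depend on the chosen decomposition of $Z$.

The map $g\mapsto(\langle g,M_b^yg\rangle)_{y,b}$ takes values in a product of simplices with vertex set $\Omega$. Our shadow is the image of the uniform measure on $\Gamma$ under this map. The smallest face containing the atom at $g$ has vertex set
$$\Omega_g=\prod_yO_g^y.$$
Put $\Omega_*=\bigcup_g\Omega_g$.

**Proposition 5.** Suppose the list consists of $E$, $F$ and ordinary POVMs. Write $h=(i,j,(b_y))$, and regard $C(i,j)$ as a function on $\Omega$.

(a) If $G$ is additive on every $\Omega_g$, then $G=cC+\Lambda$ on $\Omega_*$, for some $c\in\mathbb R$ and some additive $\Lambda$ on $\Omega$.

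(b) Let $Z$ be additive on $\Omega$, with $Z\le cC$ on $\Omega_*$. If $c=0$, then $\hat Z\le0$. If $c\neq0$ has sign $\pm$, there is a probability vector $\lambda$ such that
$$\hat Z\le|c|\sum_k\lambda_k\hat L_k^\pm,$$
and $\lambda$ is concentrated at $k^\pm(g)$ for every $g$ with $Z=cC$ on $\Omega_g$.

*Proof.* (a) Write $G$ on $\Omega_g$ as a sum of coordinate functions $\varphi_g^y$. If $g,g'$ are adjacent, then $\Omega_g\cap\Omega_{g'}$ is a nonempty product set by (6). Hence each $\varphi_g^y-\varphi_{g'}^y$ is constant on its domain.

Apply Lemma 4 to every ordinary POVM and subtract $\sum_y\ell_y(b_y)$ from $G$. What remains on $\Omega_g$ is an additive function $G_g(i,j)$ on $R_g$. For adjacent $g,g'$, these functions agree on $R_g\cap R_{g'}$.

Define $H(i,j)=G_{e_i}(i,j)$. If $(i,j)\in R_g$, then $g$ is equal or adjacent to $e_i$, so $G_g(i,j)=H(i,j)$. In particular, $H$ is additive on each $R_{u_k}$. This gives
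$$H(i,j)+H(j,i)=H(i,i)+H(j,j)\quad\text{for all }i,j.$$
So the symmetric part of $H$ is additive. Every antisymmetric $3\times3$ matrix has the form $cC(i,j)+\psi(j)-\psi(i)$, by a dimension count. This proves (a).

(b) Write $Z=z(i)+z'(j)+\sum_yz_y(b_y)$, where $y$ runs over the ordinary POVMs. Put
$$m_y(i)=\max_{b\in O_{e_i}^y}z_y(b),\qquad Z_1(i,j)=z(i)+z'(j)+\sum_ym_y(i).$$
The function $Z_1$ is additive on $\mathbb Z_3^2$. Its value at $(i,j)$ is the maximum of $Z$ over the points of $\Omega_{e_i}$ with second coordinate $j$. Thus $Z_1\le cC$.

If $Z=cC$ on $\Omega_g$, then $Z_1=cC$ on $R_g$. Indeed, by (6) every $(i,j)\in R_g$ extends to a point of $\Omega_g\cap\Omega_{e_i}$.

For every real $t$,
$$\sum_{b:\,z_y(b)>t}M_b^y\le\sum_{i:\,m_y(i)>t}E_i.$$
This holds because the left side is a positive contraction that annihilates every $e_i$ with $m_y(i)\le t$. (It is a form of the cut condition in Aaronson's flow construction [15].) Integrating over $t$ gives $\sum_bz_y(b)M_b^y\le\sum_im_y(i)E_i$. Hence $\hat Z\le\hat Z_1$.

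If $c=0$, then $Z_1\le0$, so $\hat Z_1\le(\max Z_1)I\le0$. Otherwise Lemma 1 gives
$$Z_1\le|c|\sum_k\lambda_kL_k^\pm\le cC,$$
and the operator inequality follows in the same way. If $Z_1=cC$ on $R_g$, then every $L_k^\pm$ with $\lambda_k>0$ equals $\pm C$ on $R_g$. This forces $k=k^\pm(g)$. ∎

## 5. Locality to first order

We first replace Alice's continuum of PVMs by finitely many formal measurements.

A *datum* is a family $(\alpha_a,\sigma_a)_{a=1}^{14}$, with $\alpha_a:\Gamma\to[0,1]$ and $\sigma_a$ Hermitian on $\mathbb C^3$, such that
$$\sum_a\alpha_a(g)=1\ \text{ for all }g,\qquad\sum_a\sigma_a=\sigma_*:=\operatorname{tr}_A\tau_{6/7}.$$
The data form a polyhedron.

A labelling $r:\{1,\dots,14\}\to\mathbb Z_3$ is *$\pm$-faithful* if $\alpha_a(g)>0$ implies $r(a)=k^\pm(g)$. A datum is *admissible* if every $\sigma_a$ is positive definite and, for each sign,
$$\sum_a\operatorname{tr}\sigma_a\hat L_{r(a)}^\pm<0\quad\text{for every }\pm\text{-faithful }r.\tag{8}$$
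An unfaithful labelling stays unfaithful under small perturbations. So the admissible data form a relatively open subset of the polyhedron.

A rank-one PVM $(\Pi_a)$ of Alice defines the datum
$$\alpha_a(g)=\langle\eta_g,\Pi_a\eta_g\rangle,\qquad\sigma_a=\operatorname{tr}_A[(\Pi_a\otimes I)\tau_{6/7}].$$

**Lemma 6.** There are finitely many admissible data $(\alpha^x,\sigma^x)$, $x=1,\dots,m$, whose convex hull contains the data of all rank-one PVMs.

*Proof.* We show first that the datum of a rank-one PVM is admissible. The noise term gives $\sigma_a\ge I/294$.

Let $r$ be $\pm$-faithful, and put $P_k=\sum_{r(a)=k}\Pi_a$. Then $\eta_g$ lies in the range of $P_{k^\pm(g)}$. Thus $K$ and its complement $A_2\oplus A_3$ are invariant under all the $P_k$. So $P$ restricts to a PVM on $A_2\oplus A_3$. Lemma 2, with (3) and (4), gives (8).

Every admissible datum has a relative neighbourhood that is a polytope of admissible data: intersect the polyhedron with a small cube. The data of rank-one PVMs form a compact set, so finitely many such polytopes cover them. Take all their vertices. ∎

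Fix these $m$ data. They do not depend on $\varepsilon$. For a finite list $(M^y)$ of Bob's POVMs, define three *behaviours*, meaning arrays of probabilities $p(a,b|x,y)$:
$$p^0=\frac19\sum_g\alpha_a^x(g)\langle g,M_b^yg\rangle,\qquad p^1=\operatorname{tr}\sigma_a^xM_b^y,\qquad p^2=\frac{\operatorname{tr}M_b^y}{42}.$$
All three are nonnegative, normalized and no-signalling. The behaviours $p^0$ and $p^2$ are local.

Since $\tau_{5/6}=\frac{35}{36}\tau_{6/7}+\frac1{36}\cdot\frac I{42}$, the behaviour corresponding to $\rho_\varepsilon$ is
$$p_\varepsilon=(1-\varepsilon)p^0+\frac\varepsilon{36}(35p^1+p^2).\tag{9}$$
Formula (9) is affine in the datum. For the datum of a rank-one PVM, it gives the Born probabilities of $\rho_\varepsilon$.

A *Bell functional* is a linear functional $\mathcal B(p)=\sum\beta(a,b|x,y)\,p(a,b|x,y)$ such that
$$\mathcal B(s,h):=\sum_{x,y}\beta(s_x,h_y|x,y)\le0$$
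for all deterministic strategies $s$ of Alice and $h$ of Bob. In a fixed finite scenario, the local behaviours form a polytope. It is cut out of the normalized arrays by finitely many inequalities $\mathcal B\le0$, since constants can be absorbed by normalization.

**Proposition 7.** For every finite list of Bob's POVMs and every Bell functional $\mathcal B$,
$$\mathcal B(p^0)=0\ \Longrightarrow\ \mathcal B(p^1)\le0.$$

*Proof.* Mixing and post-processing Bob's measurements act linearly on behaviours and preserve locality. Composing $\mathcal B$ with such a map, we may assume by §4.2 that the list consists of $E$, $F$ and ordinary POVMs.

Put
$$Z_a^x(h)=\sum_y\beta(a,h_y|x,y),\qquad G^x=\max_aZ_a^x.$$
Then $\sum_xG^x\le0$ on $\Omega$.

The behaviour $p^0$ is generated by choosing $g$ uniformly and then drawing all $s_x$ and $h_y$ independently, with laws $\alpha^x(g)$ and $\langle g,M^yg\rangle$. Since $\mathcal B(p^0)=0$, every pair $(s,h)$ of positive probability satisfies
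$$0=\sum_xZ_{s_x}^x(h)\le\sum_xG^x(h)\le0.$$
Hence $\sum_xG^x=0$ on $\Omega_*$, and
$$G^x=Z_a^x\ \text{ on }\Omega_g\quad\text{whenever }\alpha_a^x(g)>0.\tag{10}$$
In particular, $G^x$ is additive on every $\Omega_g$. By Proposition 5(a), $G^x=c_xC+\Lambda^x$ on $\Omega_*$, with $\Lambda^x$ additive.

Fix $x$. We claim that
$$\sum_a\operatorname{tr}\sigma_a^x(\hat Z_a^x-\hat\Lambda^x)\le0.\tag{11}$$
Apply Proposition 5(b) to each function $Z_a^x-\Lambda^x$, which is at most $c_xC$ on $\Omega_*$. If $c_x=0$, every term of (11) is nonpositive.

Otherwise let $\pm$ be the sign of $c_x$, and let $\lambda^a$ be the resulting probability vectors. Choose $r(a)$ to maximize $\operatorname{tr}\sigma_a^x\hat L_k^\pm$ over $k$ in the support of $\lambda^a$. By (10), $r$ is $\pm$-faithful. The left side of (11) is at most $|c_x|\sum_a\operatorname{tr}\sigma_a^x\hat L_{r(a)}^\pm$, which is negative by (8). This proves (11).

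Summing (11) over $x$ gives
$$\mathcal B(p^1)\le\operatorname{tr}\sigma_*\hat\Lambda,\qquad\text{where }\Lambda=\sum_x\Lambda^x.$$
On all of $\Omega_*$ we have $\Lambda=cC$, with $c=-\sum_xc_x$. Apply Proposition 5(b) to $\Lambda$. If $c\ne0$, one probability vector would be concentrated at each of the three labels $k^\pm(u_k)=k$, which is impossible. So $c=0$ and $\hat\Lambda\le0$. ∎

## 6. One model for all measurements

We now prove part 2 of the Theorem. The remaining issue is uniformity over Bob's measurements.

**Step 1: a bounded number of settings suffices.** Let $n=14^m$ be the number of Alice's deterministic strategies $s$. Consider POVMs $M$ on $\mathbb C^3$ with nine outcomes, allowing zero effects. Let $\mathcal K_\varepsilon(M)$ be the set of probability vectors $\mu(s)$ for which there are numbers $q(s,b)\ge0$ with
$$\sum_bq(s,b)=\mu(s),\qquad\sum_{s:\,s_x=a}q(s,b)=p_\varepsilon(a,b|x,M).$$
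This is a compact convex subset of a simplex of dimension $n-1$. We claim that
$$\bigcap_M\mathcal K_\varepsilon(M)\ne\emptyset\quad\text{for all sufficiently small }\varepsilon>0.\tag{12}$$

Suppose (12) fails along a sequence $\varepsilon_\nu\to0$. By Helly's theorem, for each $\nu$ there are $n$ POVMs $M^{1,\nu},\dots,M^{n,\nu}$ whose sets have empty intersection. The behaviour $p_{\varepsilon_\nu}$ for this list is nonlocal, because in a local model the law of Alice's strategy would belong to all $n$ sets.

All these behaviours belong to one finite scenario. After passing to a subsequence, a single Bell functional satisfies
$$\mathcal B(p_{\varepsilon_\nu})>0\quad\text{for all }\nu,\tag{13}$$
and the POVMs converge, $M^{y,\nu}\to M^y$.

**Step 2: the limit.** For each $\nu$, the first term of (9) contributes at most zero to (13). So the second term contributes a positive amount, which tends to zero. Passing to the limit, the behaviours of the limiting list satisfy
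$$\mathcal B(p^0)=0,\qquad35\,\mathcal B(p^1)+\mathcal B(p^2)\ge0.$$
Proposition 7 gives $\mathcal B(p^1)\le0$, and locality of $p^2$ gives $\mathcal B(p^2)\le0$. Therefore $\mathcal B(p^2)=0$.

The behaviour $p^2$ has a local model in which $s$ is uniform and independent of $h$. Hence some strategy $h^0$ satisfies $\mathcal B(s,h^0)=0$ for all $s$.

**Step 3: such a functional cannot be violated.** Changing the $y$th coordinate of $h^0$ to $b$ shows that
$$\gamma_{y,b}(s):=\sum_x\left[\beta(s_x,b|x,y)-\beta(s_x,h_y^0|x,y)\right]\le0.$$
For any nonnegative no-signalling behaviour $p$,
$$\mathcal B(p)=\mathbb E\,\mathcal B(s,h^0)+\sum_{y,b}p(b|y)\,\mathbb E_{y,b}\,\gamma_{y,b}(s)\le0.$$
Here the $s_x$ are independent. They have laws $p(\cdot|x)$ under $\mathbb E$ and laws $p(\cdot,b|x,y)/p(b|y)$ under $\mathbb E_{y,b}$. Terms with $p(b|y)=0$ are omitted. This contradicts (13) and proves (12).

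**Step 4: the model.** Choose $\mu$ in the intersection (12), and let the hidden variable be $s\sim\mu$.

Given a rank-one PVM, Alice writes its datum as a convex combination of the $m$ fixed data, using Lemma 6. She samples $x$ with those weights and outputs $s_x$. Given a nine-outcome POVM $M$, Bob takes the corresponding numbers $q(s,b)$ and outputs $b$ with probability $q(s,b)/\mu(s)$. Since (9) is affine in the datum, this reproduces the statistics of $\rho_\varepsilon$.

Every PVM is a coarse-graining of a rank-one PVM. Every POVM on $\mathbb C^3$ is a mixture of POVMs with at most nine nonzero effects, because the nonzero effects of an extreme POVM are linearly independent. The same hidden variable therefore works for all PVMs of Alice and all POVMs of Bob. ∎

**Scope.** The family $\rho_\varepsilon$, the measurements and the violation are explicit. The constant $\varepsilon_0$ comes from compactness, and we give no numerical value for it. We do not claim that the dimensions are minimal, and we do not decide the question for two qubits or for Werner states.
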